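# The top homology of the Torelli group in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Torelli group $\mathcal I_g$ has cohomological dimension $3g-5$. We compute $H_{3g-5}(\mathcal I_g;\mathbb Z)$ as an $\mathrm{Sp}_{2g}(\mathbb Z)$-module for every $g\ge2$. It is induced from the sign-twisted Lie representation of $S_g$, and it has an explicit basis of fundamental classes of Mess subgroups. We also prove that $H_{3g-6}(\mathcal I_g;\mathbb Z)$ is torsion-free.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ and let $H=H_1(\Sigma;\mathbb Z)$. The Torelli group $\mathcal I=\mathcal I_g$ is the kernel of $\mathrm{Mod}(\Sigma)\to \mathrm{Sp}(H)=\mathrm{Sp}_{2g}(\mathbb Z)$.

**Previous results.** Bestvina, Bux and Margalit [BBM] proved that $\operatorname{cd}\mathcal I_g=3g-5$ and that $H_{3g-5}(\mathcal I_g;\mathbb Z)$ is infinitely generated. Gaifullin [G1] extended infinite generation to all degrees from $2g-3$ to $3g-5$. The top group has been computed in two cases.

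- For $g=2$, Mess [M2] showed that $\mathcal I_2$ is free, with one generator for each symplectic splitting of $H$.
- For $g=3$, Hain [H] computed the part of $H_4(\mathcal I_3;\mathbb Z[1/2])$ fixed by $-1$. Spiridonov [S] then proved that $H_4(\mathcal I_3;\mathbb Z)$ is induced from the module $\mathbb Z^3/\mathbb Z$ over $S_3\ltimes \mathrm{SL}_2(\mathbb Z)^3$.

The recent advances [MP, G2, G3] concern low degrees. To my knowledge, for $g\ge4$ no generating set of the top group was known, nor whether it is finitely generated over $\mathrm{Sp}_{2g}(\mathbb Z)$.

**New results.** A *plane* is a rank two subgroup of $H$ on which the intersection form is unimodular. A *splitting* is an unordered set of $g$ pairwise orthogonal planes. Each ordering of a splitting determines a *Mess class* $m(V_1,\dots,V_g)\in H_{3g-5}(\mathcal I_g)$, defined in §2.2. Fix a total order on the set of planes, and call a tuple of planes *normal* if its first entry is its least. A splitting has $(g-1)!$ normal orderings.

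**Theorem A.** *Let $g\ge2$.*

1. *Let $\mathbf k$ be $\mathbb Z$ or a prime field. The Mess classes of the normal orderings of all splittings form a basis of $H_{3g-5}(\mathcal I_g;\mathbf k)$.*
2. *There is an isomorphism of $\mathrm{Sp}_{2g}(\mathbb Z)$-modules*
$$H_{3g-5}(\mathcal I_g;\mathbb Z)\cong \operatorname{Ind}_{S_g\ltimes \mathrm{SL}_2(\mathbb Z)^g}^{\mathrm{Sp}_{2g}(\mathbb Z)}H_{g-1}(\mathrm{Conf}_g(\mathbb C);\mathbb Z).$$
*Here $\mathrm{Conf}_g(\mathbb C)$ is the space of $g$ distinct ordered points, $S_g$ permutes the points, and $\mathrm{SL}_2(\mathbb Z)^g$ acts trivially.*

The inducing module is $\mathrm{Lie}_g\otimes\mathrm{sgn}$, where $\mathrm{Lie}_g$ is the multilinear part of the free Lie ring on $g$ letters [C]. For $g=3$ it is Spiridonov's $\mathbb Z^3/\mathbb Z$. All relations among Mess classes are given by (8) in §8.

**Corollary B.** *Let $g\geq 2$.*

1. *$H_{3g-5}(\mathcal I_g;\mathbb Z)$ is a cyclic $\mathrm{Sp}_{2g}(\mathbb Z)$-module on which $-1$ acts trivially.*
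2. *$H_{3g-6}(\mathcal I_g;\mathbb Z)$ is torsion-free.*

Part 2 appears to be new even for $g=3$.

**Method.** As in [BBM, G1, S], we use the action of $\mathcal I$ on the complex of cycles $\mathcal B(x)$ of a class $x\in H$. We classify the cells that can contribute in top degree (§3). We then compute the contribution of the cells whose curves span a Lagrangian (§§4–5). The main new step is to vary $x$: every other contribution is detected by a Lagrangian cell for a different class (§§6–7). We do not use the computations of [M2, H, S].

## 2. Background

Put $n=3g-5$. Homology has coefficients in $\mathbf k$, except that homology classes of curves are integral. For a subsurface $S$, let $H(S)$ be the image of $H_1(S;\mathbb Z)$ in $H$. We use standard facts on mapping class groups [FM] and on equivariant homology [Br, Ch. VII].

### 2.1. Top-degree homology

Suppose $1\to A\to G\to B\to1$ is exact, $\operatorname{cd}A\le a$ and $\operatorname{cd}B\le b$. The Hochschild–Serre spectral sequence gives $\operatorname{cd}G\le a+b$ and
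$$H_{a+b}(G)\cong H_b(B;H_a(A)).\tag{1}$$
Suppose also that $A$ is the fundamental group of a closed oriented aspherical $a$-manifold, and that $B$ preserves the orientation. Then there is a *Gysin map* $H_j(B;C)\to H_{j+a}(G;C)$, natural in the complex of $B$-modules $C$. For $C=\mathbf k$ and $j=b$ it is the isomorphism (1).

The *abelian cycle* of commuting elements $f_1,\dots,f_j$ is the image of the fundamental class of $\mathbb Z^j$ under the homomorphism they define.

### 2.2. Mess classes

A *flag* is a chain $W_1\subset\dots\subset W_h$ of surfaces, where $W_k$ has genus $k$ and one boundary circle. Its *type* is the tuple of orthogonal planes $(V_1,\dots,V_h)$ with $H(W_k)=V_1\oplus\dots\oplus V_k$.

Let $\widehat W_k$ be $W_k$ capped with a disc. For $k\ge2$ there is the Birman sequence
$$1\to\pi_1(UT\widehat W_k)\to\mathcal I(W_k)\to\mathcal I(\widehat W_k)\to1,$$
where $UT$ denotes the unit tangent bundle. Following Mess [M1] (see also [BBM]), put $G_1=\mathcal I(W_1)=\langle T_{\partial W_1}\rangle$. For $k\geq2$, let $G_k\le\mathcal I(W_k)$ be the preimage of $G_{k-1}\le\mathcal I(\widehat W_k)$.

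Let $\mu_1=[T_{\partial W_1}]$, and let $\mu_k$ be the Gysin image of $\mu_{k-1}$. It generates $H_{3k-2}(G_k)\cong\mathbf k$. Define $m(V_1,\dots,V_g)\in H_n(\mathcal I)$ to be the image of $\mu_{g-1}$ for a flag in $\Sigma$ of type $(V_1,\dots,V_{g-1})$.

Such flags exist because $\mathrm{Mod}(\Sigma)$ surjects onto $\mathrm{Sp}(H)$. Any two differ by a mapping class preserving every $V_i$. Composing with mapping classes supported in the genus one layers of the flag, we may take it to lie in $\mathcal I$. So $m$ is well defined, and
$$f\cdot m(V_1,\dots,V_g)=m(fV_1,\dots,fV_g)\qquad(f\in \mathrm{Sp}(H)).\tag{2}$$

### 2.3. The complex of cycles

A *cycle* is a finite nonnegative real combination of isotopy classes of oriented essential simple closed curves. An oriented multicurve is *reduced* if it supports no nonzero null-homologous cycle. Equivalently, no nonempty subcollection is null-homologous. Indeed, a null-homologous cycle on a multicurve bounds a locally constant function on the complement, and one takes the boundary of the region where this function is maximal.

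Let $0\ne x\in H$. The *cells* of $\mathcal B(x)$ are indexed by the reduced multicurves $M$ such that $x$ is a strictly positive combination of the classes of the components. The closed cell $P_M$ is the polytope of cycles in class $x$ supported on $M$. Its vertices are integral cycles.

The *pieces* of $M$ are the components of $\Sigma$ cut along $M$. For a piece $R$, the group $\mathrm{PMod}(R)$ is taken with the boundary circles regarded as punctures. The *classes of $M$* are the homology classes of its components. Put

- $r(M)$ = the rank of the span of the classes of $M$;
- $s(M)$ = the number of pieces of positive genus;
- $b(M)$ = $|M|$ minus the number of distinct classes;
- $e(M)=r(M)+s(M)-b(M)-2$.

We use the following known facts; they are also collected in [S, §2].

- $\mathcal B(x)$ is contractible, and $\dim P_M=|M|-r(M)$ [BBM, Theorem E and Lemma 2.1].
- The stabilizer $\mathcal I_M$ fixes every component of $M$ [I], hence also every piece.
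- The kernel $\mathrm{Tw}(M)$ of $\mathcal I_M\to\prod_R\mathrm{PMod}(R)$ is central and isomorphic to $\mathbb Z^{b(M)}$. It is generated by the maps $T_\gamma T_{\gamma'}^{-1}$ with $\gamma,\gamma'\in M$ homologous ([V], [BBM, §6]).
- $\operatorname{cd}\mathcal I_M\le 3g-3-s(M)-|M|+b(M)$ [BBM, Lemma 6.13]. Equivalently,
$$\dim P_M+\operatorname{cd}\mathcal I_M\le n-e(M).\tag{3}$$

One has $e(M)\ge0$ (see Lemma 3.1). Call $M$ *tight* if $e(M)=0$. Call it *Lagrangian* if $r(M)=g$, or equivalently $s(M)=0$.

For $\mathcal I$-invariant subcomplexes $A'\subset A$, the skeleton filtration gives a spectral sequence
$$E^1_{p,q}=\bigoplus_M H_q(\mathcal I_M)\ \Longrightarrow\ H^{\mathcal I}_{p+q}(A,A').$$
The sum is over representatives of the orbits of $p$-cells in $A$ but not in $A'$. By (3), $E^1_{p,q}=0$ for $p+q>n$, and only tight cells contribute when $p+q=n$. In particular, enlarging $A$ induces an injection on $H_n^{\mathcal I}(A,A')$.

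The groups $F_p=H_n^{\mathcal I}(A'\cup A^{(p)},A')$ therefore filter $H_n^{\mathcal I}(A,A')$, and
$$F_p/F_{p-1}\hookrightarrow\ker d^1\subset E^1_{p,n-p}.$$
For $z\in F_p$, we write $z_M\in H_{n-p}(\mathcal I_M)$ for the components of its image.

## 3. Tight multicurves

We label the boundary circles of a piece by their homology classes, using the boundary orientation.

**Lemma 3.1.** *A nonempty reduced multicurve $M$ has $e(M)\ge0$. If $M$ is tight, its pieces can be grouped into* blocks *of three kinds:*

- *a* handle: *one piece of positive genus with boundary $u,-u$;*
- *a* node: *a four-holed sphere with boundary $u,-u,v,-v$;*
- *a* theta: *two pairs of pants with boundaries $u,v,-u-v$ and $-u,-v,u+v$, where $u,v,u+v$ are classes of $M$.*

*Here $u,v$ are independent. Moreover:*

(a) *The incidence graph between blocks and classes of $M$ is a tree. If there are $t$ thetas, there are $r(M)+t$ distinct classes.*

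(b) *The image of $\mathcal I_M$ in $\prod_R\mathrm{PMod}(R)$ is a product $\prod K_R$ over the handles and nodes. The group $K_R$ is the corresponding image for the closed surface obtained from $R$ by gluing oppositely labelled circles.*

*Proof.* Suppose first that $b(M)=0$. If $r(M)=1$, then $M$ is one curve, $e(M)=0$, and its piece is a handle. If $r(M)\ge2$, then $e(M)\ge0$, with equality only when $r(M)=2$ and $s(M)=0$. In that case $g=2$, and we have a node or a theta.

Otherwise choose $\gamma,\gamma'\in M$ with the same class $u$. They cut $\Sigma$ into $S_1$ and $S_2$, where
$$H(S_1)\cap H(S_2)=\mathbb Zu,\qquad H(S_1)+H(S_2)=u^\perp .$$
Glue the two boundary circles of $S_i$ together. This gives a closed surface $\Sigma_i$ of genus between $2$ and $g-1$, with a multicurve $M_i$. The homology of $S_i$ injects into that of both $\Sigma$ and $\Sigma_i$, so $M_i$ is reduced. In the obvious notation,
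$$r=r_1+r_2-1,\qquad s=s_1+s_2,\qquad b=b_1+b_2+1.$$
Hence $e=e_1+e_2$. Induction on the genus gives $e\ge0$, the blocks, and (a), the two trees being joined at $u$.

A mapping class fixing $u^\perp$ pointwise acts on $H$ as a power of $T_\gamma$. So, up to boundary twists, a pair $(f_1,f_2)\in\mathrm{Mod}(S_1)\times\mathrm{Mod}(S_2)$ defines an element of $\mathcal I$ exactly when each $f_i$ acts trivially on $H(S_i)$. The same condition on $f_i$ characterizes membership in $\mathcal I(\Sigma_i)$ up to boundary twists. This proves (b) by induction. ∎

We record two consequences of (a). Each branch of the tree at a class $u$ gives a connected subsurface $S$ with boundary $u,-u$. These subsurfaces are glued cyclically to form $\Sigma$. Hence:

(c) If several curves have class $u$, each has different blocks on its two sides. If only one does, it has the same block on both sides.

When there are several branches, $H(S)\cap H(\Sigma\setminus S)=\mathbb Zu$. Hence:

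(d) Two blocks with a common class have classes spanning a group of rank three. A class of $M$ lying in the span of the classes of one block, or of two such blocks, is one of their classes.

For the last assertion, any other class is separated from these blocks in the tree by one of their classes $u$. If it lay in their span, it would lie in $\mathbb Zu$.

A *null curve* is an essential null-homologous simple closed curve.

**Lemma 3.2.** *Let $R$ be a node with boundary $\pm u,\pm v$. The group $K_R$ is free, with a basis of twists about null curves, one from each $K_R$-orbit. It acts transitively on the curves in $R$ of class $u+v$, and on those of class $u-v$.*

*Proof.* There are three $\mathrm{PMod}(R)$-orbits of nonperipheral curves, with classes $0$, $\pm(u+v)$ and $\pm(u-v)$. Let $\gamma$ be any non-null one, and let $\delta$ be a null curve meeting it twice. Then $\mathrm{PMod}(R)$ is free on $T_\gamma,T_\delta$.

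The transvections along $u,v,[\gamma]$ generate $\mathbb Z^3$. So $K_R$ is the kernel of the exponent sum in $T_\gamma$, and it is free on the twists about $T_\gamma^k\delta$, $k\in\mathbb Z$. The assertions about orbits follow because $\mathrm{PMod}(R)=K_R\langle T_\gamma\rangle$ and distinct basis elements are not conjugate. ∎

**Lemma 3.3.** *Let $S$ be a handle of genus $h$. Then $\operatorname{cd}K_S\le3h-2$. The group $H_{3h-2}(K_S)$ is generated by the images of the groups $H_{3h-2}(\mathcal I(W))$, where $W\subset S$ has genus $h$ and one boundary circle.*

*Proof.* Regard $S$ as a closed surface $C$ with two punctures. By the proof of Lemma 3.1, $K_S$ is the subgroup of $\mathrm{PMod}(S)$ acting trivially on $H(S)$. Pushing the punctures along loops $u_1,u_2$ lies in $K_S$ exactly when $[u_1]=[u_2]$ in $H_1(C;\mathbb Z)$.

If $h=1$, the Birman sequence identifies $K_S$ with the commutator subgroup of the fundamental group of a once-punctured torus. This subgroup is generated by the conjugates of the peripheral loop, which are twists $T_{\partial W}^{\pm1}$.

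Let $h\ge2$. Let $\widetilde C$ be the universal abelian cover of $C$. Put $X=(\widetilde C\times\widetilde C)/\mathbb Z^{2h}$, with the diagonal action, and let $X^0\subset X$ be the complement of the preimage of the diagonal of $C\times C$. The Birman sequence restricts to
$$1\to\pi_1X^0\to K_S\to\mathcal I(C)\to1.$$
Since $X^0$ is an open aspherical 4-manifold, $\operatorname{cd}\pi_1X^0\le3$. By (1), $\operatorname{cd}K_S\le3h-2$ and
$$H_{3h-2}(K_S)=H_{3h-5}(\mathcal I(C);H_3(X^0)).$$

The fibration $\widetilde C\to X\to C$ shows that $H_4(X)=0$. It also identifies $H_3(X)$ with the deck-invariant part of $H_1(\widetilde C)$. An invariant class can be represented outside any compact set, so it has zero intersection with every class. The surface $\widetilde C$ has one end, so its intersection pairing is nondegenerate. Thus $H_3(X)=0$.

The set $X\setminus X^0$ is a disjoint union of copies of $C$, permuted transitively by the deck group. By the Thom isomorphism, $H_3(X^0)\cong H_4(X,X^0)$ is free on the boundaries of their tubular neighbourhoods. Each boundary is a copy of $UT C$. Its fundamental group is the kernel of $\mathcal I(W)\to\mathcal I(C)$, where $W$ is the complement of a suitable disc containing both punctures.

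Choose one such $W$ for each boundary. The inclusions $\mathcal I(W)\to K_S$ give an isomorphism of $\mathcal I(C)$-modules $\bigoplus_WH_3(UTC)\to H_3(X^0)$. Naturality of (1) finishes the proof. ∎

## 4. The Lagrangian cells

Let $\mathcal B^\circ(x)$ be the subcomplex of non-Lagrangian cells. In this section, $E^1$ refers to the pair $(\mathcal B(x),\mathcal B^\circ(x))$.

### 4.1. A basis of the top diagonal

A *frame* $Q$ of a tight multicurve is a choice of one null curve in each node. A *framed cell* is a pair $(M,Q)$ in which $M$ is a tight Lagrangian cell and $Q$ is a frame. Then $M\cup Q$ is a pants decomposition. Also $b(M)=g-2$ and $\dim P_M=g-2+t$, where $t$ is the number of thetas.

Lifting the free bases of Lemma 3.2 to twists on $\Sigma$ gives
$$\mathcal I_M\cong \mathrm{Tw}(M)\times\prod_{R\text{ a node}}K_R.\tag{4}$$
So $\bigoplus_pE^1_{p,n-p}$ has a basis indexed by the $\mathcal I$-orbits of framed cells. The basis element $[M,Q]$ is the oriented cell $P_M$ tensored with the abelian cycle formed by a basis of $\mathrm{Tw}(M)$, followed by the twists about $Q$. In general it is defined up to sign.

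Suppose there are no thetas. The distinct classes are then independent, so the map $\prod T_\gamma^{k_\gamma}\mapsto\sum k_\gamma\gamma$ identifies $\mathrm{Tw}(M)\otimes\mathbb R$ with the tangent space of $P_M$. We use the same basis to orient both. With this convention, the sign of $[M,Q]$ depends only on an ordering of $Q$, and is alternating in that ordering.

In this case $Q$ cuts $\Sigma$ into $g$ genus one subsurfaces, one for each class of $M$. Their homology groups form a splitting $\mathcal U$. This splitting is *generic for $x$*, meaning that none of its planes is orthogonal to $x$. The class of $M$ in $V\in\mathcal U$ is the primitive vector in the direction of the $V$-component of $x$.

The curves of $Q$ are the edges of a tree with vertex set $\mathcal U$. The cyclic arrangement in (c) gives a cyclic order on the edges at each vertex, so this is a *ribbon tree*. The curves of $M$ correspond to its corners.

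The splitting and the ribbon tree determine the $\mathcal I$-orbit of $(M,Q)$. Indeed, two framed cells with the same data differ by a homeomorphism preserving each plane and each class of $M$. Twists about $M$ correct it to an element of $\mathcal I$.

A *normal path* is a tree on $\mathcal U$ that is a path starting at the least plane. It has a unique ribbon structure.

**Proposition 4.1.** *Let $c\in E^1_{p,n-p}$ satisfy $d^1c=0$.*

1. *If $p\ne g-2$, then $c=0$.*
2. *If $p=g-2$ and the coefficients of all normal paths on $\mathcal U$ vanish, then all coefficients with splitting $\mathcal U$ vanish.*

### 4.2. Functionals from real configurations

Let $R_i$ be finitely many spheres with $m_i\ge3$ punctures, and put $d=\sum(m_i-3)=\operatorname{cd}\prod\mathrm{PMod}(R_i)$. On each sphere choose a *polygon*, that is, an embedded circle through all the punctures.

Call a nonperipheral essential curve *standard* if it has a representative meeting the polygon twice. Standard curves correspond to divisions of the punctures into two cyclic intervals, each of length at least two. In particular, distinct standard pants decompositions are inequivalent under the pure mapping class group.

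**Lemma 4.2.** *For $K\le\prod\mathrm{PMod}(R_i)$ there is a linear map $\phi:H_d(K)\to\mathbf k$ with the following property. Let $\mathcal P$ be a pants decomposition whose twists lie in $K$. The value of $\phi$ on their abelian cycle is $\pm1$ if $\mathcal P$ is $K$-equivalent to a standard decomposition, and $0$ otherwise.*

*Proof.* We use the standard description of the real points of $\overline{\mathcal M}_{0,m}$; see [D]. Let $\mathcal M=\prod\mathcal M_{0,m_i}$, with universal cover the product $\mathcal T$ of Teichmüller spaces. The real configurations in the dihedral orders of our polygons form a closed submanifold $C\cong\mathbb R^d$ of $\mathcal M$. Let $\widetilde C\subset\mathcal T$ be the lift on which the real circles are our polygons. Define $\phi$ by intersection with the image of $\widetilde C$ in $\mathcal T/K$.

Near the point where $\mathcal P$ is pinched, take cross-ratio coordinates $t_1,\dots,t_d$ in which the boundary is $\prod t_i=0$. Let $\Theta$ be the torus $|t_1|=\dots=|t_d|=\epsilon$, and let $\widetilde\Theta\subset\mathcal T$ be the component of its preimage on which $\mathcal P$ is short. The image of $\widetilde\Theta$ in $\mathcal T/K$ maps homeomorphically to $\Theta$ and represents the abelian cycle.

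The torus $\Theta$ meets the real locus transversally at the $2^d$ points $t_i=\pm\epsilon$. There is one for each choice of dihedral orders compatible with the dual trees of $\mathcal P$. At these points the short curves are standard for the real circles. So the intersection number is $0$ or $\pm1$, and if it is nonzero, a $K$-translate of $\mathcal P$ is standard.

Conversely, suppose $\mathcal P$ is standard. Then $\Theta$ meets $C$, so $f\widetilde\Theta$ meets $\widetilde C$ for some pure mapping class $f$. Thus $f\mathcal P$ is standard, which forces $f\mathcal P=\mathcal P$ and $f\widetilde\Theta=\widetilde\Theta$. ∎

### 4.3. Four relations

Write $c(M,Q)$ for the coefficients of $c$. Let $(M,Q)$ be a framed $p$-cell, and let $\gamma\in M$ be homologous to another component. Then $N=M\setminus\gamma$ is a Lagrangian cell with $b(N)=g-3$. Let $R$ be the piece of $N$ containing $\gamma$. By (c), it is a union of two pieces from different blocks of $M$.

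Let $K=\mathcal I_N/\mathrm{Tw}(N)$ and $d=3g-3-|N|$. By (1), $H_{n-p}(\mathcal I_N)\cong H_d(K)$. The tight $p$-cells containing $N$ are the multicurves $N\cup\gamma'$ with $\gamma'$ homologous to a component of $N$. A framed cell $(N\cup\gamma',Q')$ contributes to $H_d(K)$ the abelian cycle of the twists about $\gamma'\cup Q'$. The $N$-component of $d^1c$ is the sum of these contributions over $\mathcal I_N$-orbits, with coefficients $\pm c(N\cup\gamma',Q')$.

Choose polygons on the pieces of $N$ for which $\gamma\cup Q$ is standard. Lemma 4.2 gives
$$\sum_{\gamma'\cup Q'\text{ standard}}\pm\, c(N\cup\gamma',Q')=0.\tag{5}$$
By (d), in every term $\gamma'$ lies in $R$ and has a class belonging to one of the two merged blocks. Outside $R$, the frame $Q'$ agrees with $Q$, since each node there has only one standard null curve.

We may give the boundary circles of $R$ any cyclic order in which the curves of $\gamma\cup Q$ enclose intervals. Listing the intervals in the following orders gives all the terms of (5).

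**(R1) Two thetas.** Use the order $(v_1,v_2,w_1,w_2)$, where $\gamma$ encloses $\{v_1,v_2\}$. The other standard curve has class $\pm(v_2+w_1)$, which belongs to neither block. Hence $c(M,Q)=0$.

**(R2) A theta and a node.** Use the order $(v_1,w,-w,v_2,v_3)$, where $v_1+v_2+v_3=0$ and $\gamma$ encloses $\{v_2,v_3\}$. The null curve encloses $\{w,-w\}$. The only other possible $\gamma'$ encloses $\{v_3,v_1\}$. Hence
$$c(M,Q)=\pm c(N\cup\gamma',Q).$$
The new cell still has a theta with the same three classes, and it has one curve fewer in the class $[\gamma]$.

For two nodes, the boundary of $R$ is $\pm u,\pm v,\pm w$. The curve $\gamma$ encloses $\{u,v,-v\}$, and $Q$ contains curves $\delta_v,\delta_w$ enclosing $\{v,-v\}$ and $\{w,-w\}$. We need this case only when $M$ has no thetas, and we name the vertices of the tree by their classes.

**(R3)** Use the order $(u,v,-v,-u,w,-w)$. There is one other term. It has the same frame, and $\gamma'$ encloses $\{v,-v,-u\}$. So interchanging two consecutive edges at a vertex changes the coefficient at most by a sign.

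**(R4)** Use the order $(u,v,-v,w,-w,-u)$. There is a third standard null curve $\delta_u$, and there are three terms:

| $\gamma'$ encloses | null curves | edges among $u,v,w$ |
|---|---|---|
| $u,v,-v$ | $\delta_v,\delta_w$ | $uv,\ uw$ |
| $v,-v,w$ | $\delta_u,\delta_v$ | $wu,\ wv$ |
| $-v,w,-w$ | $\delta_u,\delta_w$ | $vu,\ vw$ |

The curves $\delta_u,\delta_v,\delta_w$ bound a pair of pants. So the three terms have the same splitting, and their other edges agree. A signed sum of their coefficients is zero.

### 4.4. Proof of Proposition 4.1

(1) There are no framed cells when $p<g-2$. Let $p>g-2$ and suppose $c_M\ne0$. Then $M$ has a theta, with classes $u,v,u+v$. The following argument is modelled on those in genus two and three in [BBM, S].

Suppose the class $u+v$ is represented more than once. Take a curve $\gamma$ in this class adjacent to the theta. By (R1), the block on its other side is a node. By (R2), we can lower the multiplicity of $u+v$ while keeping a nonzero coefficient. So we may assume that a single curve $\gamma$ has class $u+v$.

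Now $N=M\setminus\gamma$ is a cell, because the weight of $\gamma$ can be moved to curves of classes $u$ and $v$. It is tight and Lagrangian, and the theta has become a node $R$. Every $p$-cell containing $N$ is obtained by adding a non-null curve in some node $R'$. Its stabilizer is the product (4) for $N$ with the factor $K_{R'}$ omitted.

Apply the projection $\mathcal I_N\to\mathcal I_N/K_R$ to the equation $(d^1c)_N=0$. Terms with $R'\ne R$ vanish, since they factor through a group of cohomological dimension $n-p-1$. For $R'=R$, the stabilizer maps isomorphically. By Lemma 3.2, there is at most one orbit of added curves for each of the classes $u+v$, $u-v$, $v-u$. The class $-u-v$ is excluded by reducedness.

Hence $c_{M'}\ne0$ for a cell $M'$ with a theta whose classes are $\{v,u-v,u\}$ or $\{u,v-u,v\}$. The positive cone on these classes strictly contains the cone on $u,v$. Repeating the argument produces infinitely many classes among the cells in the support of $c$. This is impossible, because $c$ is supported on finitely many $\mathcal I$-orbits.

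(2) By (R3), whether a coefficient vanishes depends only on the underlying tree. Root all trees on $\mathcal U$ at the least plane. If some tree has a nonzero coefficient, choose one that maximizes the sum of the distances to the root.

Suppose a vertex $u$ has two children $v,w$. Choose a ribbon structure in which the edges $uv,uw$ are consecutive, and apply (R4). One of the other two trees has a nonzero coefficient, and both have a larger sum of distances. This is a contradiction, so the chosen tree is a normal path. ∎

It follows that $H_n^{\mathcal I}(\mathcal B(x),\mathcal B^\circ(x))=F_{g-2}$. We obtain a map
$$\lambda_x:H_n(\mathcal I)\to H_n^{\mathcal I}(\mathcal B(x),\mathcal B^\circ(x))\hookrightarrow E^1_{g-2,\,2g-3}.$$
Let $\lambda_{x,\mathcal U}$ be its component on the framed cells with splitting $\mathcal U$.

## 5. Evaluating the Mess classes

A tree on an ordered vertex set is *increasing* if every vertex but the first has exactly one earlier neighbour. The only increasing path starting at the first vertex visits the vertices in order.

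Fix a flag $W_1\subset\dots\subset W_h$ of type $(V_1,\dots,V_h)$, and vectors $y_i\in V_i$. When $y_i\ne0$, write $y_i=\kappa_ia_i$ with $\kappa_i>0$ and $a_i$ primitive. Let $\alpha_i$ be the curve of class $a_i$ in the one-holed torus $\widehat W_i\setminus W_{i-1}$, or in $W_1$ if $i=1$. When $y_i=0$, read $\kappa_i\alpha_i$ as zero.

If all $y_i\ne0$, define sets $\mathcal F_k$ of pairs $(M,Q)$ in $W_k$, with $Q$ ordered. Start with $\mathcal F_1=\{(\alpha_1,\partial W_1)\}$. Each $(M,Q)\in\mathcal F_{k-1}$ and each component $\gamma$ of $M\cup\alpha_k\subset\widehat W_k$ give one element of $\mathcal F_k$, as follows:

1. In $M\cup\alpha_k$, replace $\gamma$ by two parallel copies.
2. Isotope the configuration so that the capping disc lies between the copies.
3. Remove the disc and append $\partial W_k$ to $Q$.

The result is defined up to disc-pushing, and so up to $G_k$.

Regard the outside of $W_k$ as a last vertex. Each element of $\mathcal F_k$ then has a ribbon tree on $k+1$ vertices, and the inductive step attaches a new leaf in an arbitrary corner. So $\mathcal F_k$ is in bijection with the increasing ribbon trees. We define $[M,Q]$ by the sign convention of §4.1.

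**Lemma 5.1.** *There is an acyclic $G_k$-invariant complex $D_k$ of reduced cycles in $W_k$ representing $y_1+\dots+y_k$, with $\dim D_k\le k-1$. All its curves have classes among the $a_i$. If all $y_i\ne0$, the map*
$$H_{3k-2}(G_k)=H_{3k-2}(G_k;C_*(D_k))\to H_{2k-1}(G_k;C_{k-1}(D_k))$$
*sends $\mu_k$ to $\varepsilon_k\sum_{(M,Q)\in\mathcal F_k}[M,Q]$. The sign $\varepsilon_k$ depends only on $k$.*

*Proof.* Let $D_1$ be the point $\kappa_1\alpha_1$; the claim for $k=1$ is immediate. For $k\geq2$, put $\bar D=D_{k-1}+\kappa_k\alpha_k$, a complex of cycles on $\widehat W_k$. Let $D_k$ consist of the reduced cycles on $W_k$ that map into $\bar D$ under capping.

For a multicurve $M$ on $\widehat W_k$, let $\mathsf T_M$ be the tree dual to its lift to the universal cover. By [KLS, Theorem 7.1], the multicurves on $W_k$ lying over $M$ are the vertices and edges of $\mathsf T_M$. For a vertex, the disc lies in a piece of $M$, and the cell maps isomorphically to $P_M$. For an edge, the disc lies between two copies of a component, and the cell has one extra coordinate that divides the weight between them.

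Filtering $C_*(D_k)$ by the preimages of the skeleta of $\bar D$ thus gives the graded pieces $\bigoplus_M[P_M]\otimes C_*(\mathsf T_M)$. Since trees are acyclic, $D_k\to\bar D$ is a homology isomorphism. This proves everything but the formula.

For the formula, consider the top graded piece, where $\dim P_M=k-2$. By induction, $\mu_{k-1}$ gives a sum of terms $[P_M]\otimes[A]$. Here $M$ now includes $\alpha_k$, and $A$ is the free abelian group of multitwists defining the abelian cycle. Let $\widetilde A\le G_k$ be the preimage of $A$. By naturality of the Gysin map, the corresponding contribution of $\mu_k$ is $[P_M]$ tensored with the image of the fundamental class under
$$H_*(\widetilde A)=H_*(\widetilde A;C_*(\mathsf T_M))\to H_{*-1}(\widetilde A;C_1(\mathsf T_M)).\tag{6}$$

Realize $A$ by commuting diffeomorphisms supported in disjoint annuli that miss $M$. The associated $UT\widehat W_k$-bundle over the torus $BA$ is a closed oriented aspherical manifold with fundamental group $\widetilde A$. The action on $\mathsf T_M$ is dual to the hypersurfaces
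$$Y_\gamma=BA\times UT\widehat W_k|_\gamma\qquad(\gamma\in M).$$
The map (6) is the Mayer–Vietoris boundary map. It sends the fundamental class to the sum of the cooriented classes $[Y_\gamma]$.

Let $\gamma^+$ and $\gamma^-$ be the left and right copies of $\gamma$. The group of the torus $Y_\gamma$ is generated by lifts of the generators of $A$, by $T_{\gamma^+}T_{\gamma^-}^{-1}$, and by $T_{\partial W_k}$. The extra direction in the cell is $\gamma^+-\gamma^-$. So this term is the basis element obtained by doubling $\gamma$.

All orientations here are determined by those of $A$, $P_M$, $\gamma$ and the surface, by the same rule in every term. Reordering the generators to match §4.1 also uses the same permutation in every term. Hence the sign depends only on $k$. ∎

Apply the lemma with $k=g-1$, where the $y_i$ are the components of $x$. Adding the cycle of class $y_g$ in the last one-holed torus embeds $D_{g-1}$ equivariantly in $\mathcal B(x)$. If some $y_i$ is zero, the image lies in $\mathcal B^\circ(x)$. Therefore
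$$\lambda_x\bigl(m(V_1,\dots,V_g)\bigr)=
\begin{cases}\varepsilon_{g-1}\sum_\tau[\tau]&\text{if the splitting is generic for }x,\\0&\text{otherwise.}\end{cases}\tag{7}$$
The sum is over the increasing ribbon trees $\tau$ on $(V_1,\dots,V_g)$, with edges ordered by their later endpoints.

Let $Z_{\mathcal U}\subset H_n(\mathcal I)$ be the span of the normal Mess classes of $\mathcal U$.

**Corollary 5.2.** *Let $\mathcal U$ be generic for $x$.*

1. *The map $\lambda_{x,\mathcal U}$ kills the Mess classes of every other splitting.*
2. *It sends the normal Mess classes of $\mathcal U$ to a basis of $\lambda_{x,\mathcal U}(H_n(\mathcal I))$.*

*In particular, the normal Mess classes of all splittings are linearly independent.*

*Proof.* Part 1 follows from (7). By (7), the matrix of coefficients of normal paths in normal Mess classes is diagonal with entries $\pm1$. By Proposition 4.1(2), these coefficients determine any element of the image. This gives part 2. Independence follows because every splitting is generic for some $x$. ∎

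## 6. Comparing complexes of cycles

We need one space related to all the complexes $\mathcal B(x)$. We adapt the minimizing cycles of [BBM, §3] to a convex space of length functions.

Let $\mathcal L$ be the set of finite formal sums
$$\ell=\sum_X s_X\,X+\sum_\beta t_\beta\,\beta,\qquad s_X,t_\beta\ge0,\quad\sum_X s_X=1.$$
Here $X$ runs over the points of Teichmüller space, regarded as a set, and $\beta$ runs over the unoriented essential curves. Give $\mathcal L$ the weak topology defined by its finite-dimensional faces. Every compact subset lies in such a face. The group $\mathcal I$ is torsion-free and acts freely on Teichmüller space, so it acts freely on $\mathcal L$.

Put
$$\ell(\gamma)=\sum_X s_X\operatorname{length}_X(\gamma)+\sum_\beta t_\beta\, i(\beta,\gamma),$$
and extend linearly to cycles. Call a cycle *minimal* if it minimizes $\ell$ in its homology class.

**Lemma 6.1.** *Let $0\ne x\in H$.*

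1. *The minimal cycles in class $x$ form a closed cell of $\mathcal B(x)$. Call its multicurve $\mathrm{Min}_x(\ell)$. Every cycle supported on $\mathrm{Min}_x(\ell)$ is minimal in its own class.*
2. *For a subcomplex $A$, the set $\mathcal L_x(A)=\{\ell:\mathrm{Min}_x(\ell)\text{ is a cell of }A\}$ is open.*
3. *Let $\nu$ be a finite sum of curves. If $\mathrm{Min}_x(\ell)$ does not cross $\nu$, then $\mathrm{Min}_x(\ell+t\nu)=\mathrm{Min}_x(\ell)$ for all $t\ge0$. If some cycle in class $x$ does not cross $\nu$, then neither does $\mathrm{Min}_x(\ell+t\nu)$ for large $t$, uniformly for $\ell$ in a compact set.*
4. *Each $\mathcal L_x(P_M)$ is contractible.*

*Proof.* (1) Two operations shorten a cycle without changing its class. One is subtracting a null-homologous subcollection. The other is replacing two crossing curves by their oriented resolution in minimal position. The latter strictly decreases every hyperbolic length and increases no intersection number.

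Given a cycle in class $x$, linear programming on its support gives a rational one of no greater length. Write it as $c/k$ with $c$ integral. There are only finitely many integral cycles of bounded length, so we may replace $c$ by a shortest integral cycle in class $kx$. The two operations show that its support is a reduced multicurve. Thus $c/k\in\mathcal B(x)$, and it is no shorter than some vertex. Vertices are integral, so a shortest vertex exists, and it is minimal.

The same operations, with small weights, show that every minimal cycle is supported on a reduced multicurve. Averages of minimal cycles are minimal, so the union of their supports is a cell $M$. Some minimal cycle $c$ has support exactly $M$.

Let $c_1$ be any cycle supported on $M$. If a homologous cycle $c_2$ were shorter, then $c-\epsilon c_1+\epsilon c_2$ would be a cycle shorter than $c$ for small $\epsilon$. So $c_1$ is minimal. In particular, the minimal cycles in class $x$ are exactly the points of $P_M$.

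(2) Locally on a finite-dimensional face, only finitely many vertices have length below a given bound. Hence $\mathrm{Min}_x(\ell')\subset\mathrm{Min}_x(\ell)$ for $\ell'$ near $\ell$.

(3) The first assertion is immediate. For the second, a vertex crossing $\nu$ has length at least $t$, while a fixed cycle not crossing $\nu$ has bounded length.

(4) Since $M$ is reduced, some linear functional $\varphi$ on $H\otimes\mathbb R$ is positive on all its classes. Choose a hyperbolic metric $X$ in which each $\gamma\in M$ has length $\varphi([\gamma])$. Choose $\nu$ so that the only curves not crossing it are the components of $M$.

Put $\ell_M=X+t\nu$ with $t$ large. By (3), minimal cycles in class $x$ use only components of $M$, possibly reversed. Such a cycle has length at least $\varphi(x)$, with equality exactly when no component is reversed. So $\mathrm{Min}_x(\ell_M)=M$.

For $\ell\in\mathcal L_x(P_M)$ and $0\le s<1$, it follows that $\mathrm{Min}_x((1-s)\ell+s\ell_M)=\mathrm{Min}_x(\ell)$. Thus $\mathcal L_x(P_M)$ is star-shaped about $\ell_M$. ∎

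**Lemma 6.2.** *For $G\le\mathcal I$ and $G$-invariant subcomplexes $A'\subset A\subset\mathcal B(x)$, there are isomorphisms*
$$H^G_*(\mathcal L_x(A),\mathcal L_x(A'))\cong H_*^G(A,A').$$
*They are natural for inclusions of groups and of pairs. For $(A,A')=(\mathcal B(x),\varnothing)$ they give the identity of $H_*(G)$.*

*Proof.* Consider the singular simplices $\sigma$ lying in some $\mathcal L_x(P_M)$. A nonempty intersection of closed cells is a closed cell, so there is a least such cell $P(\sigma)$. Let $S_*(A)$ be spanned by the simplices with $P(\sigma)\subset A$. By the small simplices theorem, it computes the homology of $\mathcal L_x(A)$.

The action on simplices is free. So the acyclic carrier theorem gives an $\mathcal I$-equivariant, augmentation-preserving chain map $S_*(\mathcal B(x))\to C_*(\mathcal B(x))$ sending each $\sigma$ into $C_*(P(\sigma))$.

Its restriction $S_*(A)\to C_*(A)$ is a homology isomorphism when $A$ is a closed cell, by Lemma 6.1(4). Both sides take unions to sums and intersections to intersections. Mayer–Vietoris and direct limits give the same conclusion for all $A$. Now pass to pairs and to equivariant homology. ∎

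## 7. The Mess classes generate

We prove Theorem A(1) by induction on $g$. Assume it for all genera $h$ with $2\le h<g$. This assumption is empty when $g=2$.

Fix $0\ne x\in H$, and let $F_p$ be the resulting filtration of $H_n(\mathcal I)$. Fix a primitive vector $a(V)$ in every plane $V$. For a splitting $\mathcal U$, put
$$x_{\mathcal U}=x+\sum_{V\in\mathcal U,\ V\perp x}a(V),\qquad\lambda_{\mathcal U}=\lambda_{x_{\mathcal U},\,\mathcal U}.$$
The splitting $\mathcal U$ is generic for $x_{\mathcal U}$, so Corollary 5.2 applies to $\lambda_{\mathcal U}$.

### 7.1. Markings

Let $M$ be a tight $p$-cell of $\mathcal B(x)$, with handles $S_j$ of genera $h_j<g$. A *marking* $\xi$ of $M$ consists of

- an $\mathcal I_M$-orbit of frames, and
- for each $j$, a normal tuple that is the type of a flag of length $h_j$ in $S_j$.

Choose a frame $Q_\xi$ and flags representing $\xi$. Let $G_\xi\le\mathcal I_M$ be the direct product of $\mathrm{Tw}(M)$, the group generated by the twists about $Q_\xi$, and the Mess groups $G_{h_j}$ of the flags. Its dimension is
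$$b(M)+|Q_\xi|+\sum_j(3h_j-2)=3g-3-s(M)-|M|+b(M)=n-p.$$
Let $[\xi]\in H_{n-p}(\mathcal I_M)$ be the image of its fundamental class.

Two flags of the same type in $S_j$ differ by an element of $\mathcal I_M$ supported in $S_j$. To see this, argue as in §2.2 and then correct by a boundary twist. So $[\xi]$ is well defined up to sign.

**Lemma 7.1.** *The classes $[\xi]$ generate $H_{n-p}(\mathcal I_M)$.*

*Proof.* By Lemma 3.1(b), formula (1) and the Künneth theorem,
$$H_{n-p}(\mathcal I_M)\cong\bigotimes_{R\text{ a node}}H_1(K_R)\otimes\bigotimes_jH_{3h_j-2}(K_{S_j}).$$
There are no Tor terms, since homology in the degree of the cohomological dimension is torsion-free.

Let $W$ have genus $h<g$ and one boundary circle. Then $H_{3h-2}(\mathcal I(W))$ is generated by the classes $\mu_h$ of flags of normal type. This is clear for $h=1$. For $h\ge2$ it follows from the induction hypothesis and the Gysin isomorphism. Now apply Lemmas 3.2 and 3.3. ∎

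Given $\xi$, let $y^{(j)}$ be the sum of the vectors $a(V)$ over its $j$th tuple, and put $x'=x+\sum_jy^{(j)}$. For the $j$th flag and these vectors, let $(M_j,Q_j)\in\mathcal F_{h_j}$ be the element whose tree is the path through the vertices in order. Put
$$M'=M\cup\bigcup_jM_j,\qquad Q'=Q_\xi\cup\bigcup_jQ_j.$$
Then $M'$ is a cell of $\mathcal B(x')$, with
$$r(M')=r(M)+\sum h_j=g,\quad b(M')=b(M)+\sum(h_j-1),\quad \dim P_{M'}=p+\sum(h_j-1).$$
So $(M',Q')$ is a framed cell, with the same thetas as $M$.

If there are no thetas, let $\mathcal U(\xi)$ be the splitting of $(M',Q')$. Its planes orthogonal to $x$ are exactly those in the tuples of $\xi$. Hence $x'=x_{\mathcal U(\xi)}$.

### 7.2. Detection

**Proposition 7.2.** *The classes $[\xi]$ form a basis of $H_{n-p}(\mathcal I_M)$. Suppose $z\in F_p$ and $[\xi]$ has a nonzero coefficient in $z_M$. Then $M$ has no thetas, and $\lambda_{\mathcal U(\xi)}(z)\ne0$.*

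*Proof.* Fix $\xi$, and with it $x'$, $M'$ and $Q'$. Let $A'\subset\mathcal B(x')$ consist of the cells whose multicurves contain no $\mathcal I$-translate of $M'$. By §2.3, $H_n^{\mathcal I}(\mathcal B(x'),A')$ contains the subgroup
$$J=H_n^{\mathcal I}(A'\cup\mathcal I\cdot P_{M'},A').$$
It is free on the orbits of framed cells with multicurve $M'$.

Let $A_1$ be the $p$-skeleton of $\mathcal B(x)$, and let $A_0$ be $A_1$ with the orbit of the open cell of $M$ removed. If $\mathrm{Min}_{x'}(\ell)$ contains $fM'$ with $f\in\mathcal I$, then $\mathrm{Min}_x(\ell)$ contains $fM$, by Lemma 6.1(1). So there is an inclusion of pairs
$$(\mathcal L_x(A_1),\mathcal L_x(A_0))\subset(\mathcal L,\mathcal L_{x'}(A')).$$
By Lemma 6.2, it induces a map
$$\rho:H_{n-p}(\mathcal I_M)=H_n^{\mathcal I}(A_1,A_0)\to H_n^{\mathcal I}(\mathcal B(x'),A').$$
By construction, for $z\in F_p$ the image of $z$ in the last group is $\rho(z_M)$.

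**Claim.** *For every marking $\eta$ of $M$, the class $\rho[\eta]$ lies in $J$. Its coefficient at $[M',Q']$ is a unit if $\eta=\xi$, and zero otherwise.*

Let $W^{(j)}$ be the largest surface in the $j$th flag of $\eta$. The class $[\eta]$ comes from a generator of
$$H_n^{G_\eta}(\mathcal L_x(P_M),\mathcal L_x(\partial P_M))\cong H_{n-p}(G_\eta)\cong\mathbf k .$$

*Case 1: for some $j$ and some $V$ in the $j$th tuple of $\xi$, we have $a(V)\notin H(W^{(j)})$.*

Write $H(S_j)=H(W^{(j)})\oplus\mathbb Zu$, where $\mathbb Zu$ is the radical of the form on $H(S_j)$. The vector $a(V)$ lies in a plane in $H(S_j)$, so it is not in the radical. Thus it is neither contained in nor orthogonal to $H(W^{(j)})$. Therefore every translate of $M'$ crosses $\nu=\partial W^{(j)}$.

Let $O\subset\mathcal L$ be the set where $\mathrm{Min}_{x'}$ does not cross $\nu$. It is $G_\eta$-invariant and lies in $\mathcal L_{x'}(A')$. Since $\nu$ is separating, some cycle in class $x'$ does not cross it.

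Let $A$ be $P_M$ or $\partial P_M$. By Lemma 6.1(3), the flow $\ell\mapsto\ell+t\nu$ preserves both $\mathcal L_x(A)$ and $O$, and it eventually carries each compact set into $O$. So $\mathcal L_x(A)\cap O\to\mathcal L_x(A)$ is a homology isomorphism. Our generator therefore comes from a pair contained in $\mathcal L_{x'}(A')$, and $\rho[\eta]=0$. Note that $\eta\ne\xi$ in this case.

*Case 2: all these vectors lie in the corresponding groups $H(W^{(j)})$.*

Let $D$ be the product of the complexes of Lemma 5.1 for the flags of $\eta$ and the vectors $y^{(j)}$. The span of the classes of $M$ and the groups $H(W^{(j)})$ form a direct sum. So adding cycles embeds $P_M\times D$ as a $G_\eta$-invariant subcomplex of $\mathcal B(x')$.

We check that for every face $P_N$ of $P_M$,
$$\mathcal L_{x'}(P_N\times D)\subset\mathcal L_x(P_N).$$
Let $\ell$ lie in the left side, and let $c+c'$ be minimal for $x'$, with $c\in P_N$ and $c'\in D$. Then $c$ is minimal for $x$. If $c_1$ is any minimal cycle for $x$, then $c_1+c'$ is minimal for $x'$. So $c_1$ is supported on $\mathrm{Min}_{x'}(\ell)$. The part of $c_1$ inside the surfaces $W^{(j)}$ is null-homologous, by the direct sum decomposition. It vanishes by reducedness, and so $c_1\in P_N$.

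Both sides of this inclusion are acyclic, by Lemma 6.2. Mayer–Vietoris over the faces shows that
$$(\mathcal L_{x'}(P_M\times D),\mathcal L_{x'}(\partial P_M\times D))\subset(\mathcal L_x(P_M),\mathcal L_x(\partial P_M))$$
is a homology isomorphism. Hence $\rho[\eta]$ is the image of a generator of $H_n^{G_\eta}(P_M\times D,\partial P_M\times D)$ under the inclusion into $(\mathcal B(x'),A')$. Since $\dim(P_M\times D)\le\dim P_{M'}$, it lies in $J$.

Suppose some $y^{(j)}$ has a zero component in a plane of the $j$th tuple of $\eta$. Then $\eta\ne\xi$, the complex $P_M\times D$ has no Lagrangian cells, and $\rho[\eta]=0$.

Otherwise, apply Lemma 5.1 to each factor. Up to a unit, $\rho[\eta]$ is the sum of the terms
$$\pm\Bigl[M\cup\bigcup_jM_j'',\ Q_\eta\cup\bigcup_jQ_j''\Bigr]$$
whose multicurve is a translate of $M'$. Here $(M_j'',Q_j'')$ runs over the set $\mathcal F_{h_j}$ for the $j$th flag of $\eta$.

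Suppose $f\in\mathcal I$ carries one of these framed cells to $(M',Q')$. Since $f$ preserves homology classes, it preserves $M$, and hence each piece of $M$. So $fQ_\eta=Q_\xi$ and $fQ_j''=Q_j$.

The curves $Q_j''$ cut $S_j$ into a pair of pants and $h_j$ genus one subsurfaces. The planes of the latter are the entries of the $j$th tuple of $\eta$. With the pair of pants as last vertex, the dual tree is increasing for that tuple. By comparison with $Q_j$, it is also the path through the $j$th tuple of $\xi$.

The two tuples thus have the same entries. They have the same first entry because both are normal. Since the path is increasing, they have the same order. Therefore $\eta=\xi$. When $\eta=\xi$, exactly one term has these trees, namely $[M',Q']$. This proves the Claim.

The Claim and Lemma 7.1 show that the classes $[\xi]$ form a basis. If $[\xi]$ occurs in $z_M$, the image of $z$ in $H_n^{\mathcal I}(\mathcal B(x'),A')$ lies in $J$ and has a nonzero coefficient at $[M',Q']$.

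Since $\mathcal B^\circ(x')\subset A'$, this image factors through $H_n^{\mathcal I}(\mathcal B(x'),\mathcal B^\circ(x'))$. By Proposition 4.1, that group is carried by the cells of dimension at most $g-2$. If $M$ had a theta, then $\dim P_{M'}>g-2$, so all those cells would lie in $A'$ and the image would vanish. Hence $M$ has no thetas, and $[M',Q']$ has a nonzero coefficient in $\lambda_{x'}(z)$. That is, $\lambda_{\mathcal U(\xi)}(z)\ne0$. ∎

### 7.3. Proof of Theorem A(1)

Independence was proved in Corollary 5.2. We show by induction on $p$ that $F_p\subset\sum_{\mathcal U}Z_{\mathcal U}$, starting from $F_{-1}=0$.

For $z\in F_p$, let $\mathrm{Spl}_p(z)$ be the finite set of splittings $\mathcal U(\xi)$ for which $[\xi]$ occurs in some component $z_M$. By Proposition 7.2:

- $\mathrm{Spl}_p(z)$ is empty exactly when $z\in F_{p-1}$;
- $\lambda_{\mathcal U}(z)\ne0$ for every $\mathcal U\in\mathrm{Spl}_p(z)$.

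Let $z\in F_p$ and $\mathcal S=\mathrm{Spl}_p(z)$. By Corollary 5.2, there is $w\in\sum_{\mathcal U\in \mathcal S}Z_{\mathcal U}$ with $\lambda_{\mathcal U}(z-w)=0$ for all $\mathcal U\in \mathcal S$. Let $q\ge p$ be least such that $w\in F_q$.

Since $\lambda_{\mathcal U}(w)=0$ for $\mathcal U\notin \mathcal S$, we have $\mathrm{Spl}_q(w)\subset \mathcal S$. Also $\mathrm{Spl}_q(z)\subset \mathcal S$. Hence $\mathrm{Spl}_q(z-w)\subset \mathcal S$, and this set is empty by the choice of $w$. So $z-w\in F_{q-1}$.

If $q>p$, this gives $w\in F_{q-1}$, contradicting the choice of $q$. Thus $z-w\in F_{p-1}$, which completes both inductions. ∎

## 8. The module structure

**Proof of Theorem A(2).** Take $\mathbf k=\mathbb Z$. We have shown that $H_n(\mathcal I)=\bigoplus_{\mathcal U}Z_{\mathcal U}$. Every Mess class of $\mathcal U$, normal or not, is killed by $\lambda_{\mathcal U'}$ for all $\mathcal U'\ne\mathcal U$. It therefore lies in $Z_{\mathcal U}$.

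By (2), $\mathrm{Sp}(H)$ permutes the summands transitively. The stabilizer of $\mathcal U=\{V_1,\dots,V_g\}$ is $S_g\ltimes \mathrm{SL}_2(\mathbb Z)^g$. It acts on $Z_{\mathcal U}$ through $S_g$, permuting the classes $m_\sigma=m(V_{\sigma(1)},\dots,V_{\sigma(g)})$. It remains to identify this $S_g$-module.

In the exterior algebra on symbols $e_{ij}=e_{ji}$ with $i\ne j$, put
$$\Omega_\sigma=\bigwedge_{k=2}^g\ \sum_{j<k}e_{\sigma(j)\sigma(k)}.$$
Its expansion is the sum of the edge monomials of the trees that are increasing for $\sigma$. Formula (7) is obtained from this expansion, up to a fixed sign, by replacing each tree with the sum of its ribbon structures. That replacement is injective. So is $\lambda_x$ on $Z_{\mathcal U}$, when $\mathcal U$ is generic for $x$. Therefore
$$\sum_\sigma c_\sigma m_\sigma=0\iff\sum_\sigma c_\sigma\Omega_\sigma=0.\tag{8}$$

The space $\mathrm{Conf}_g(\mathbb C)$ is aspherical. Its first homology is free on the classes $e_{ij}$ dual to the winding numbers, and $H_{g-1}$ is free of rank $(g-1)!$ [A]. Let $\tau_\sigma$ be the class of the torus
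$$z_{\sigma(1)}=0,\qquad z_{\sigma(k)}=k\,e^{i\theta_k}\quad(2\le k\le g).$$
Abelianization gives a map $H_{g-1}(\mathrm{Conf}_g(\mathbb C))\to\bigwedge^{g-1}H_1(\mathrm{Conf}_g(\mathbb C))$ that sends $\tau_\sigma$ to $\Omega_\sigma$.

Follow this map by taking the coefficients of the normal paths. The composite sends the $(g-1)!$ normal classes $\tau_\sigma$ to a basis of $\mathbb Z^{(g-1)!}$. By the rank count, it is an isomorphism. So the $\tau_\sigma$ generate $H_{g-1}(\mathrm{Conf}_g(\mathbb C))$ and satisfy exactly the relations of the $\Omega_\sigma$. By (8), $m_\sigma\mapsto\tau_\sigma$ is an isomorphism of $S_g$-modules. ∎

For $g=3$ we have $\Omega_{123}=e_{12}\wedge(e_{13}+e_{23})$. Thus $\Omega_{123}=\Omega_{213}$ and $\Omega_{123}+\Omega_{231}+\Omega_{312}=0$. Up to the indexing of the planes, these are the two relations found in [S].

**Proof of Corollary B.** The group $\mathrm{Sp}(H)$ is transitive on ordered splittings, and $-1$ fixes each of them. So part 1 follows from (2) and Theorem A(1).

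For every prime $p$, Theorem A(1) shows that $H_n(\mathcal I;\mathbb Z)\otimes\mathbb F_p\to H_n(\mathcal I;\mathbb F_p)$ is surjective. By the universal coefficient theorem, $\mathrm{Tor}(H_{n-1}(\mathcal I;\mathbb Z),\mathbb F_p)=0$. This proves part 2. ∎

## References

[A] V. I. Arnold, *The cohomology ring of the colored braid group*, Math. Notes 5 (1969).

[BBM] M. Bestvina, K.-U. Bux, D. Margalit, *The dimension of the Torelli group*, J. Amer. Math. Soc. 23 (2010), 61–105.

[Br] K. S. Brown, *Cohomology of Groups*, Springer, 1982.

[C] F. R. Cohen, *The homology of $\mathcal C_{n+1}$-spaces, $n\geq 0$*, in Lecture Notes in Math. 533, Springer, 1976.

[D] S. Devadoss, *Tessellations of moduli spaces and the mosaic operad*, Contemp. Math. 239 (1999).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[G1] A. A. Gaifullin, *On infinitely generated homology of Torelli groups*, Algebra i Analiz 35:6 (2023), 87–134.

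[G2] A. A. Gaifullin, *Finite generation, algebraicity, and representation stability for homology of Torelli groups*, arXiv:2606.13517.

[G3] A. A. Gaifullin, *Finite generation of the second homology group of the genus three Torelli group*, arXiv:2611.20353.

[H] R. Hain, *The rational cohomology ring of the moduli space of abelian 3-folds*, Math. Res. Lett. 9 (2002).

[I] N. V. Ivanov, *Subgroups of Teichmüller Modular Groups*, Amer. Math. Soc., 1992.

[KLS] R. P. Kent IV, C. J. Leininger, S. Schleimer, *Trees and mapping class groups*, J. Reine Angew. Math. 637 (2009); arXiv:math/0611241.

[M1] G. Mess, *Unit tangent bundle subgroups of the mapping class groups*, IHES preprint, 1990.

[M2] G. Mess, *The Torelli groups for genus 2 and 3 surfaces*, Topology 31 (1992).

[MP] D. Minahan, A. Putman, *The second rational homology of the Torelli group*, preprint, 2025.

[S] I. A. Spiridonov, *The top homology group of the genus 3 Torelli group*, arXiv:2208.10326.

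[V] W. R. Vautaw, *Abelian subgroups of the Torelli group*, Algebr. Geom. Topol. 2 (2002).
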